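# Every lattice has a polynomially well-conditioned basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every lattice of rank $n$ has a basis $b_1,\dots,b_n$ whose dual basis satisfies $\|b_i\|\,\|b_i^*\|=O(n^8)$ for all $i$. The best previous bound was $n^{O(\log n)}$, due to Seysen (1993), and it was open whether a polynomial bound holds. We deduce polynomial bounds for Gram–Schmidt decay, for lattice distortion, for the discrete John theorem of Tao and Vu, and for Mordell's Waring problem for quadratic forms. The proof uses the remainder and exchange steps of the generalized Euclidean algorithm of Klein and Reuter. Instead of driving the index of one sublattice down to 1, we make the indices of two sublattices equal and cancel them against each other.

## 1. Introduction

Let $b_1,\dots,b_n$ be a basis of a lattice $L$, and let $b_1^*,\dots,b_n^*$ be its dual basis, so that $\langle b_i,b_j^*\rangle$ is $1$ for $i=j$ and $0$ otherwise. The *Seysen condition number* of the basis is $\max_i\|b_i\|\,\|b_i^*\|$. Let $S(L)$ be its minimum over all bases of $L$.

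Classical reduction theory gives a short basis of $L$ and a short basis of the dual lattice $L^*$. Bounding $S(L)$ requires two such bases that are dual to each other.

Håstad and Lagarias [HL] proved $S(L)\le\exp(O(n^{1/3}))$. Seysen [Se] improved this to $n^{O(\log n)}$, which to my knowledge has remained the best bound. Bennett, Dadush and Stephens-Davidowitz [BDS] call the correct bound a "major open question" and raise the possibility that it is polynomial. We prove that it is.

Norms of linear maps are operator norms, and $\kappa(T)=\|T\|\,\|T^{-1}\|$. The successive minima of $L$ are $\lambda_i(L)$. All implied constants are absolute.

**Theorem 1.** There is an absolute constant $C$ with the following property. Every lattice $L$ of rank $n$ can be written as $L=T\Delta\mathbb Z^n$, where $\Delta=\operatorname{diag}(d_1,\dots,d_n)$ with $0<d_1\le\dots\le d_n$, and
$$\kappa(T)\le Cn^8,\qquad d_i\le\lambda_i(L)\le 6n^{3/2}d_i .$$
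In particular, $S(L)\le Cn^8$.

The last claim holds because the basis $b_i=d_iTe_i$ has dual basis $b_i^*=d_i^{-1}T^{-\top}e_i$.

In the other direction, $S(L)\ge\lambda_1(L)\lambda_1(L^*)$, and this is $\Omega(n)$ for the self-dual lattices of Conway and Thompson [MH]. So the worst case of $S(L)$ is $n^{\Theta(1)}$.

Theorem 1 has the following consequences, which are stated precisely and proved in Section 7.

| Quantity | Best previous bound known to me | This paper |
|---|---|---|
| Gram–Schmidt decay of the best basis | $n^{O(\log n)}$ [LLS] | $O(n^8)$ |
| Gap between lattice distortion and its lower bound from successive minima | $n^{O(\log n)}$ [BDS] | $O(n^{19})$ |
| Dilation in the discrete John theorem | $n^{O(\log n)}$ [BH]; see also [So] | $O(n^9)$ |
| Number of squares $g_{\mathbb Z}(n)$ in the quadratic Waring problem | $e^{O(\sqrt n)}$ [BCIL] | $O(n^{36})$ |

### The method

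Klein and Reuter [KR] compute a lattice basis starting from linearly independent lattice vectors. They reduce a further vector modulo the parallelepiped of these vectors and exchange one of them for the remainder. Cramer's rule gives the exact change in the index of the sublattice they span. The process is repeated until the index is 1. With a suitable pivoting rule the vectors stay short, but there is no such guarantee for the dual vectors.

We use the same two operations to reach a *prescribed large* index, which can be done with both sides under control. For a lattice with a single length scale, the proof has four steps.

1. Cut $L$ into a sublattice $A$ and a quotient $B$, each of about half the rank.
2. Find a sublattice of $A^*$ with a well-conditioned basis and a cyclic quotient, of some order $N$.
3. By exchanges, find such a sublattice of $B$ with exactly the same index $N$.
4. Cancel the two copies of $\mathbb Z/N$. This gives an explicit basis of $L$ with an explicit inverse.

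Seysen's argument loses a polynomial factor at each of $\log n$ levels of recursion. The construction here is not recursive.

Several ingredients adapt known ideas. Lemma 2 is a randomized form of Babai's nearest-plane rounding [Ba]. The shifted basis in Lemma 4 follows Paz and Schnorr [PS]. The estimate in Lemma 5 is of the kind used to bound Schnorr's and Rankin's constants [Sc, GHKN]. Step 4 is a quantitative version of Schanuel's lemma from module theory.

## 2. Preliminaries

A lattice and its dual lie in the same Euclidean space, namely their span. A sublattice $A\subseteq L$ is *primitive* if $A=L\cap\operatorname{span}A$. We then identify $L/A$ with the orthogonal projection of $L$ onto $A^\perp$. We have
$$\det L=\det A\cdot\det(L/A),\qquad (L/A)^*=L^*\cap A^\perp .$$
The map $A\mapsto L^*\cap A^\perp$ is a bijection between the primitive sublattices of $L$ and those of $L^*$, and
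$$\det(L^*\cap A^\perp)=\det A/\det L. \tag{1}$$

For a lattice $L$ of rank $r\ge1$, define:

- $\delta(L)=(\det L)^{1/r}$;
- $\sigma(L)$, the minimum of $\delta(M)$ over nonzero sublattices $M\subseteq L$;
- $\tau(L)$, the minimum over bases of $\max_i\|\tilde b_i\|$, where the $\tilde b_i$ are the Gram–Schmidt vectors.

In each rank there is a sublattice of least determinant, and it is primitive.

A *Korkine–Zolotarev basis* is one in which each $\tilde b_{i+1}$ is a shortest nonzero vector of $L/(\mathbb Zb_1+\dots+\mathbb Zb_i)$. Minkowski's theorem gives $\lambda_1(M)\le\sqrt{\operatorname{rank}M}\;\delta(M)$. Every nonzero quotient $M$ of $L$ has $M^*\subseteq L^*$, so $\delta(M)\le1/\sigma(L^*)$. A Korkine–Zolotarev basis therefore shows that
$$\tau(L)\le\sqrt r/\sigma(L^*). \tag{2}$$

A lattice is *stable* if it has determinant 1 and all its sublattices have determinant at least 1. By (1), the dual of a stable lattice is stable.

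If $A$ and $L/A$ are stable, then so is $L$. Indeed, let $\pi$ be the projection onto $A^\perp$. Every sublattice $M\subseteq L$ satisfies $\det M\ge\det(M\cap A)\det\pi(M)\ge1$.

We use one structural result.

**Canonical filtration** (Stuhler [St], Grayson [Gr]). Every lattice $L$ has a chain of primitive sublattices $0=L_0\subset L_1\subset\dots\subset L_s=L$ and numbers $0<\delta_1<\dots<\delta_s$ such that each $\delta_a^{-1}(L_a/L_{a-1})$ is stable.

## 3. Remainders and exchanges

We first divide with remainder in a lattice of matrices, measuring the remainder in the operator norm.

**Lemma 2.** Consider real matrices of a fixed shape with at most $n$ rows and at most $n$ columns. Fix an ordered list of $m$ distinct positions. For $1\le s\le m$, let $G_s$ be a matrix supported on the first $s$ positions, whose entry in position $s$ is nonzero and has absolute value at most $t$. Then for every $X$ supported on the $m$ positions there is
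$$X'\in X+\mathbb ZG_1+\dots+\mathbb ZG_m\qquad\text{with}\qquad\|X'\|\le3t\sqrt n .$$

*Proof.* For $s=m,m-1,\dots,1$, add an integer multiple of $G_s$ to the current matrix. Choose it at random from the two integers adjacent to the real multiple that would cancel the entry in position $s$. Choose the probabilities so that the new entry $\xi_s$ has conditional mean zero.

Given the earlier choices, $\xi_s$ lies in an interval of length at most $t$. Later steps do not change it.

Let position $s$ be $(i_s,j_s)$. For unit vectors $x,y$ we have $x^\top X'y=\sum_s\xi_sx_{i_s}y_{j_s}$ and $\sum_sx_{i_s}^2y_{j_s}^2\le1$. The Azuma–Hoeffding inequality gives
$$\Pr\left[x^\top X'y>\tfrac32t\sqrt n\right]\le e^{-9n/2}.$$

The two unit spheres have $\frac14$-nets of size at most $9^n$ each. The norm $\|X'\|$ is at most twice the maximum of $x^\top X'y$ over these nets. Since $81<e^{9/2}$, a union bound finishes the proof. ∎

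In every application below, positions are ordered lexicographically.

The first application shows that a sublattice and its quotient determine a lattice up to a bounded shear.

**Lemma 3.** Let $L$ and $L'$ be lattices of rank $n$ with the same span. Suppose that $A$ is a primitive sublattice of both, and that $L/A=L'/A=B$. Then there is a linear map $E:\operatorname{span}B\to\operatorname{span}A$ with
$$L=\begin{pmatrix}I&E\\0&I\end{pmatrix}L',\qquad\|E\|\le3\sqrt n\,\tau(A)\,\tau(B^*).$$

*Proof.* Lifting a basis of $B$ to $L$ gives a linear map $\Gamma$ such that $L=\{(a+\Gamma b,\,b):a\in A,\ b\in B\}$. Define $\Gamma'$ in the same way for $L'$. Any $E=\Gamma-\Gamma'+H$ with $HB\subseteq A$ gives the required identity.

Take bases $(a_i)$ of $A$ and $(c_j)$ of $B^*$ attaining $\tau(A)$ and $\tau(B^*)$. Each map $a_ic_j^\top$ sends $B$ into $A$.

In the orthonormal Gram–Schmidt coordinates of these bases, $a_ic_j^\top$ is supported on the positions $(i',j')$ with $i'\le i$ and $j'\le j$. Its $(i,j)$ entry is $\|\tilde a_i\|\,\|\tilde c_j\|$. Apply Lemma 2 to $\Gamma-\Gamma'$ with these generators. ∎

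A *frame* in a lattice $M$ of rank $r$ is a list $U=(u_1,\dots,u_r)$ of linearly independent vectors of $M$. We view it as an invertible map $\mathbb R^r\to\operatorname{span}M$. The index of $U\mathbb Z^r$ in $M$ is $|\det U|/\det M$.

The next lemma gives well-conditioned frames that are one exchange away from being bases.

**Lemma 4.** Let $M$ have rank $r$, let $t\ge\tau(M)$, and let $q\ge32t\sqrt r$. There are a frame $U$ in $M$ and a vector $g\in M$ with $\|g\|\le t$ such that:

- (a) $g,u_1,\dots,u_{r-1}$ is a basis of $M$;
- (b) all singular values of $U$ lie in $[q/4,\,9q/4]$;
- (c) $q^r/3\le|\det U|\le3q^r$.

*Proof.* Take a basis $b_1,\dots,b_r$ attaining $\tau(M)$, and work in its orthonormal Gram–Schmidt coordinates. Put $g=b_1$ and $b_{r+1}=0$.

Call a matrix *admissible* if, for each $j$, its $j$th column lies in $b_{j+1}+\mathbb Zb_1+\dots+\mathbb Zb_j$. Every admissible matrix satisfies (a), because $(g,u_1,\dots,u_{r-1})$ arises from $(b_1,\dots,b_r)$ by an integral unitriangular transformation.

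Let $p>0$. The matrix $(b_2,\dots,b_r,0)-pI$ is the sum of an upper triangular matrix and a matrix supported on the subdiagonal. The subdiagonal part has norm at most $t$. Reduce the upper triangular part by Lemma 2, with the generators $b_ie_j^\top$ for $i\le j$. This gives an admissible matrix $U(p)$ with
$$\|U(p)-pI\|\le t+3t\sqrt r\le q/8 .$$

Start from $U_0=U(q/2)$ and exchange its columns, one at a time, for those of $U(2q)$. This gives admissible matrices $U_0,\dots,U_r$.

Each $U_i$ is within $q/4$ in norm of a diagonal matrix with diagonal entries in $\{q/2,2q\}$, so it satisfies (b). Also $|\det U_0|<q^r<|\det U_r|$.

By Cramer's rule, $|\det U_{i+1}/\det U_i|\le\|U_i^{-1}\|\,\|U_{i+1}\|\le9$. Hence the first $U_i$ with $|\det U_i|\ge q^r/3$ satisfies (c). ∎

## 4. Cutting a lattice in two

To use Lemma 3, we need a cut for which $\tau(A)\tau(B^*)$ is small.

**Lemma 5.** Let $L$ have rank $n$ and let $0<k<n$. Let $A$ be a sublattice of rank $k$ with least determinant, and put $B=L/A$. Then $\tau(A)\,\tau(B^*)\le n^{7/4}$.

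*Proof.* By (2) and $\sqrt{k(n-k)}\le n/2$, it suffices to prove
$$\sigma(A^*)\,\sigma(B)\ge\tfrac12n^{-3/4}.$$
Choose primitive sublattices $P\subseteq A^*$ and $Q\subseteq B$ with $\delta(P)=\sigma(A^*)$ and $\delta(Q)=\sigma(B)$. Let their ranks be $j$ and $j'$, and put $m=j+j'$.

Let $A'=A\cap P^\perp$, let $A''$ be the preimage of $Q$ in $L$, and let $M=A''/A'$. Then $M$ has rank $m$. It contains $A/A'=P^*$ as a primitive sublattice, with quotient $Q$.

The sublattice $P^*$ has least determinant among the rank-$j$ sublattices of $M$. This is because taking preimages in $L$ turns these into rank-$k$ sublattices and multiplies their determinants by $\det A'$.

By (1), $Q^*$ then has least determinant among the rank-$j'$ sublattices of $M^*$, and its quotient is $P$. The situation is therefore symmetric in $P$ and $Q$, and we may assume $j\le j'$.

Let $M_i$ be the quotient of $M$ by the first $i$ vectors of a Korkine–Zolotarev basis. For $0\le i<j$, Minkowski's theorem gives
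$$\delta(M_{i+1})^{m-i-1}=\frac{\delta(M_i)^{m-i}}{\lambda_1(M_i)}\ge\frac{\delta(M_i)^{m-i-1}}{\sqrt m}.$$
The minimality of $P^*$ gives $\delta(Q)\ge\delta(M_j)$. Hence
$$\delta(Q)\ge m^{-H/2}\,\delta(M),\qquad\text{where } H=\sum_{s=j'}^{m-1}\frac1s .$$
Since $\delta(M)^m=\delta(P)^{-j}\delta(Q)^{j'}$, we obtain
$$\delta(P)\delta(Q)=\bigl(\delta(Q)/\delta(M)\bigr)^{m/j}\ge m^{-mH/(2j)}.$$

The sum $H$ has $j$ terms. By convexity of $1/s$ and $j'\ge m/2$,
$$\frac{mH}{2j}\le\frac m4\left(\frac1{j'}+\frac1{m-1}\right)\le\frac34+\frac1{4(m-1)} .$$
The claim follows, since $m\le n$ and $m^{1/(m-1)}\le2$. ∎

## 5. Stable lattices

This section contains the main construction.

**Proposition 6.** Every stable lattice $L$ of rank $n$ has a basis matrix $Y$ with $\|Y\|,\|Y^{-1}\|=O(n^{15/4})$.

*Proof.* The case $n=1$ is trivial, so let $n\ge2$. Put $k=\lceil n/2\rceil$ and $l=\lfloor n/2\rfloor$, and take $A$ and $B$ from Lemma 5.

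We have $\det A^*=\det B$, because $\det L=1$. The lattices $A$ and $B^*$ are sublattices of the stable lattices $L$ and $L^*$. So (2) gives $\tau(A^*),\tau(B)\le\sqrt n$.

**Step 1: a frame in $A^*$.** Apply Lemma 4 to $A^*$ with $t=\sqrt n$ and scale $p=96n$. Call the resulting frame $W$ and the extra vector $h$. Put
$$N=[A^*:W\mathbb Z^k]=|\det W|/\det B,\qquad y=W^{-1}h .$$
By Lemma 4(b),
$$\|W\|=O(n),\qquad\|W^{-1}\|=O(1/n),\qquad\|y\|\le1. \tag{3}$$
By Lemma 4(a), $W^{-1}A^*=\mathbb Z^k+\mathbb Zy$. So $y$ has order exactly $N$ modulo $\mathbb Z^k$. Taking dual lattices gives
$$W^\top A=\{z\in\mathbb Z^k:\langle y,z\rangle\in\mathbb Z\}. \tag{4}$$

**Step 2: a frame in $B$ of nearly the same index.** Put $q=|\det W|^{1/l}$. By Lemma 4(c) and $l\le k\le l+1$,
$$32n=p/3\le q\le p\,(3p)^{1/l}=O(n).$$
The last estimate uses $3p\le864\,l$.

Apply Lemma 4 to $B$ with $t=\sqrt n$ and scale $q$. We obtain a frame $U=(u_1,\dots,u_l)$ and a vector $g$, with $\|U\|=O(n)$ and $\|U^{-1}\|=O(1/n)$. Since $q^l/\det B=N$, the index of $U\mathbb Z^l$ in $B$ lies in $[N/3,3N]$.

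**Step 3: one exchange makes the indices equal.** By Lemma 4(a), we can write $u_l=mg+\sum_{j<l}m_ju_j$ with integer coefficients. The index of $U\mathbb Z^l$ is $|m|$. So $\theta=N/m$ satisfies $1/3\le|\theta|\le3$.

The coefficient of $u_l$ in the vector $Ng$ is $\theta$. Reduce $Ng$ modulo $u_1,\dots,u_{l-1}$ to obtain the remainder
$$v=\theta u_l+\sum_{j<l}f_ju_j\ \in\ Ng+\sum_{j<l}\mathbb Zu_j,\qquad|f_j|\le\tfrac12 .$$
Exchange $u_l$ for $v$, and call the new frame $V$. Put $f=(f_1,\dots,f_{l-1},\theta-1)^\top$, so that $\|f\|=O(\sqrt n)$. Then
$$V=U(I+fe_l^\top),\qquad V^{-1}=(I-\theta^{-1}fe_l^\top)\,U^{-1}.$$
Therefore
$$\|V\|=O(n^{3/2}),\qquad\|V^{-1}\|=O(1). \tag{5}$$

Put $x=V^{-1}g$. By the definition of $v$, the vector $Nx$ is integral and its last coordinate is $1$. So $x$ has order exactly $N$ modulo $\mathbb Z^l$. By Lemma 4(a),
$$V^{-1}B=\mathbb Z^l+\mathbb Zx. \tag{6}$$

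**Step 4: cancelling the two cyclic groups.** The last row of the $l\times k$ matrix $Nxy^\top$ is $y^\top$. Keep that row, and reduce the other rows modulo integer matrices by Lemma 2. We obtain a matrix $F$ with
$$F-Nxy^\top\in\mathbb Z^{l\times k},\qquad e_l^\top F=y^\top,\qquad\|F\|\le3\sqrt n+1 .$$
In particular, $VF=U(F+fy^\top)$ has norm $O(n^{3/2})$.

Define $X:\mathbb R^k\oplus\mathbb R^l\to\operatorname{span}A\oplus\operatorname{span}B$ by
$$X=\begin{pmatrix}W^{-\top}&0\\VF&V\end{pmatrix},\qquad\text{so that}\qquad X^{-1}=\begin{pmatrix}W^\top&0\\-FW^\top&V^{-1}\end{pmatrix}.$$
By (3), (5) and the bounds on $F$ and $VF$, both matrices have norm $O(n^{3/2})$.

Let $L'=X\mathbb Z^n$. We claim that $L'\cap\operatorname{span}A=A$ and $L'/A=B$.

The points of $L'$ are $\bigl(W^{-\top}z,\ V(Fz+z')\bigr)$ with $z\in\mathbb Z^k$ and $z'\in\mathbb Z^l$. Put $\chi(z)=N\langle y,z\rangle$, which is an integer. Then
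$$Fz+\mathbb Z^l=\chi(z)\,x+\mathbb Z^l .$$

Since $y$ has order exactly $N$, the function $\chi$ takes every value modulo $N$. By (6), the second components of the points of $L'$ therefore form exactly $B$.

Since $x$ has order exactly $N$, a choice of $z'$ can make the second component vanish if and only if $N$ divides $\chi(z)$. This means $\langle y,z\rangle\in\mathbb Z$, which by (4) means $W^{-\top}z\in A$. The claim follows.

**Step 5: returning to $L$.** By Lemmas 3 and 5, there is a map $E$ with $\|E\|\le3n^{9/4}$ such that
$$Y=\begin{pmatrix}I&E\\0&I\end{pmatrix}X$$
is a basis matrix of $L$. The shear and its inverse have norm at most $1+\|E\|$. So $Y$ and $Y^{-1}$ have norm $O(n^{9/4}\cdot n^{3/2})=O(n^{15/4})$. ∎

## 6. Proof of Theorem 1

We group the canonical filtration by length scale and apply Proposition 6 to each group. One further remainder step then joins all the groups at once.

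**Scales.** Take the canonical filtration of $L$. For $\operatorname{rank}L_{a-1}<i\le\operatorname{rank}L_a$, put $\rho_i=\delta_a$. We claim that
$$\rho_i\le\lambda_i(L)\le n\rho_i. \tag{7}$$

For the lower bound, any $i$ independent lattice vectors include one outside $L_{a-1}$. That vector projects to a nonzero vector of $L_b/L_{b-1}$ for some $b\ge a$. By stability, its length is at least $\delta_b\ge\delta_a$.

For the upper bound, (2) gives $\tau(L_b/L_{b-1})\le\sqrt n\,\delta_b$. Lifting bases of these quotients for $b\le a$ gives a basis of $L_a$ with Gram–Schmidt lengths at most $\sqrt n\,\delta_a$. After reducing its Gram–Schmidt coefficients to $[-\frac12,\frac12]$, its vectors have length at most $n\delta_a$. This proves (7).

Put $R=6\sqrt n$. Let $d_i$ be the largest number of the form $R^e$, $e\in\mathbb Z$, that does not exceed $\rho_i$. Let $\Delta=\operatorname{diag}(d_i)$. By (7), $d_i\le\lambda_i(L)\le6n^{3/2}d_i$, as required.

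**Blocks.** Coarsen the filtration by merging the consecutive steps that have the same value of $d_i$. Let $Q$ be a successive quotient of the coarser filtration, and let $d$ be its common value.

The span of $Q$ is the orthogonal sum of the spans of certain $L_a/L_{a-1}$, each with $d\le\delta_a<Rd$. Let $D$ act on each of these spans as multiplication by $\delta_a$. Then $D^{-1}Q$ has a filtration with stable quotients, so it is stable.

Apply Proposition 6 to $D^{-1}Q$ and multiply by $D$. This gives a basis matrix $Y_Q$ of $Q$ with
$$\|Y_Q\|\le R\beta d,\qquad\|Y_Q^{-1}\|\le\beta/d,$$
where $\beta=O(n^{15/4})$ is the same for all blocks.

The spans of the different $Q$ are orthogonal. Let $Y$ be the block diagonal matrix with blocks $Y_Q$. Then
$$\|Y\Delta^{-1}\|\le R\beta,\qquad\|\Delta Y^{-1}\|\le\beta. \tag{8}$$

**Joining the blocks.** Let $\Pi$ be the set of positions $(i,j)$ with $d_i<d_j$. Lifting the bases $Y_Q$ to $L$ gives a basis matrix of the form $YJ$, where $J-I$ is supported on $\Pi$.

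For every integer matrix $Z$ supported on $\Pi$, the matrix $YJ(I+Z)$ is also a basis matrix of $L$. Put
$$\Xi=\Delta J(I+Z)\Delta^{-1}-I=(\Delta J\Delta^{-1}-I)+\sum_{(i,j)\in\Pi}Z_{ij}\,\Delta Je_ie_j^\top\Delta^{-1}.$$

The generator $\Delta Je_ie_j^\top\Delta^{-1}$ is supported on positions $(i',j)\in\Pi$ with $i'\le i$. Its $(i,j)$ entry is $d_i/d_j\le1/R$. By Lemma 2, we can choose $Z$ so that $\|\Xi\|\le3\sqrt n/R=1/2$.

Set $T=Y\Delta^{-1}(I+\Xi)$. Then $T\Delta=YJ(I+Z)$ is a basis matrix of $L$. By (8) and $\kappa(I+\Xi)\le3$,
$$\kappa(T)\le3R\beta^2=O(n^{1/2+15/2})=O(n^8).\qquad∎$$

## 7. Consequences

Write $\kappa_n=Cn^8\ge1$ for the bound in Theorem 1.

### Gram–Schmidt decay

**Corollary 7.** Every lattice of rank $n$ has a basis with $\|\tilde b_i\|\le\kappa_n\|\tilde b_j\|$ for all $i\le j$.

*Proof.* Take $b_i=d_iTe_i$. Then $\|\tilde b_i\|\le\|b_i\|\le d_i\|T\|$. Since $\langle\tilde b_j,b_j^*\rangle=1$, we also have $\|\tilde b_j\|\ge1/\|b_j^*\|\ge d_j/\|T^{-1}\|$. Finally, $d_i\le d_j$. ∎

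### Lattice distortion

For lattices $L_1,L_2$ of rank $n$, let $\mathcal D(L_1,L_2)$ be the least value of $\kappa(\Phi)$ over linear maps with $\Phi L_1=L_2$. Put
$$\mathcal M=\max_i\frac{\lambda_i(L_2)}{\lambda_i(L_1)}\cdot\max_i\frac{\lambda_i(L_1)}{\lambda_i(L_2)}.$$
It is shown in [BDS] that $\mathcal M\le\mathcal D(L_1,L_2)\le n^{O(\log n)}\mathcal M$.

**Corollary 8.** $\mathcal D(L_1,L_2)\le O(n^{19})\,\mathcal M$.

*Proof.* Write $L_a=T_a\Delta_a\mathbb Z^n$ as in Theorem 1, and take $\Phi=T_2\Delta_2\Delta_1^{-1}T_1^{-1}$. The bounds on the $d_i$ give $\kappa(\Delta_2\Delta_1^{-1})\le36n^3\mathcal M$. So $\kappa(\Phi)\le36n^3\kappa_n^2\mathcal M$. ∎

### The discrete John theorem

For independent lattice vectors $b_1,\dots,b_n$ and $u\in\mathbb R_{>0}^n$, consider the generalized arithmetic progression
$$P(u)=\Bigl\{\sum_iz_ib_i:\ z_i\in\mathbb Z,\ |z_i|\le u_i\Bigr\}.$$
Tao and Vu [TV] showed that the lattice points of a symmetric convex body lie between some $P(u)$ and $P(cu)$, with $c=O(n)^{3n/2}$. Berg and Henk [BH] obtained $c=n^{O(\log n)}$. They also proved that $c>n/e$ is necessary, and suggested that a linear or polynomial bound might hold.

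**Corollary 9.** Let $K\subset\mathbb R^n$ be an origin-symmetric convex body and $L\subset\mathbb R^n$ a lattice of rank $n$. There are a basis of $L$ and $u\in\mathbb R^n_{>0}$ such that
$$P(u)\subseteq K\cap L\subseteq P(cu),\qquad c=n\kappa_n=O(n^9).$$

*Proof.* By John's theorem, after a linear change of coordinates, $K$ contains the unit ball and lies in the ball of radius $\sqrt n$.

Write $L=T\Delta\mathbb Z^n$. Put $\rho=1/(\sqrt n\,\|T\|)$ and $\Omega=T[-\rho,\rho]^n$. Then $\Omega$ lies in the unit ball and contains the ball of radius $\rho/\|T^{-1}\|$. Hence $\Omega\subseteq K\subseteq n\kappa_n\Omega$.

Intersect these sets with $L$, and take $b_i=d_iTe_i$ and $u_i=\rho/d_i$. ∎

### Waring's problem for quadratic forms

In this subsection, a *square* is the square of a linear form with integer coefficients. Let $g_{\mathbb Z}(n)$ be the least $g$ such that every sum of squares in $n$ variables is a sum of $g$ squares. The problem of determining this number goes back to Mordell.

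Beli, Chan, Icaza and Liu [BCIL] proved $g_{\mathbb Z}(n)\le e^{O(\sqrt n)}$. We follow their general strategy, using Theorem 1 as the reduction theory.

**Corollary 10.** Put $\mu_n=100\kappa_n^4n^3=O(n^{35})$. Every positive definite form in $n$ variables with an integer Gram matrix and minimum at least $\mu_n$ is a sum of $n^2+4n$ squares. Consequently, $g_{\mathbb Z}(n)=O(n^{36})$.

*Proof.* By Theorem 1, after a unimodular substitution the Gram matrix is $G=\Delta T^\top T\Delta$. Put $s_i=d_i/\|T^{-1}\|$, so that $s_1\le\dots\le s_n$. Then $G-\operatorname{diag}(s_i^2)$ is positive semidefinite, and $\mu_n\le G_{ii}\le\kappa_n^2s_i^2$. In particular, $s_i\ge10\kappa_nn^{3/2}$.

Write $G-\operatorname{diag}(s_i^2)=H^\top H$ with $H$ a real $n\times n$ matrix. The $i$th column of $H$ has length at most $\kappa_ns_i$. Round the entries of $H$ to nearest integers to obtain $H_0$. This moves each column by at most $\sqrt n/2$.

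The integer matrix $G'=G-H_0^\top H_0$ arises from $G$ by subtracting $n$ squares. With $\varepsilon=1/(5n)$, the $(i,j)$ entry of $G'-\operatorname{diag}(s_i^2)$ has absolute value at most
$$\tfrac12\kappa_n\sqrt n\,(s_i+s_j)+\tfrac n4\le\varepsilon s_is_j .$$

For each pair $i<j$, put $a=\lceil\sqrt\varepsilon\,s_i\rceil$. Since $\sqrt\varepsilon\,s_i\ge1$, we have $a\le2\sqrt\varepsilon\,s_i$. Divide with remainder, rounding the quotient towards zero, to get
$$G'_{ij}=ab+r,\qquad|b|\le\sqrt\varepsilon\,s_j,\qquad|r|\le a-1\le\sqrt\varepsilon\,s_j .$$
Subtract $(ax_i+bx_j)^2+(x_i+rx_j)^2$ from the form. This clears the $(i,j)$ entry. It lowers the $i$th diagonal entry by at most $5\varepsilon s_i^2$, and the $j$th by at most $2\varepsilon s_j^2$.

After all pairs are treated, an integer diagonal matrix remains. Its $i$th entry is at least $\bigl(1-\varepsilon-5(n-1)\varepsilon\bigr)s_i^2\ge0$. By Lagrange's theorem, the remaining form is a sum of $4n$ squares. In total we used $n+n(n-1)+4n=n^2+4n$ squares.

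Now let $f$ be any sum of squares in $n$ variables. If the first assertion does not apply to $f$, then $f(v)<\mu_n$ for some primitive integer vector $v$. This includes the case that $f$ is singular, since its kernel is rational.

After a unimodular substitution, we may take $v=e_n$. Then fewer than $\mu_n$ of the squares involve $x_n$, and the others sum to a form in $n-1$ variables. Hence
$$g_{\mathbb Z}(n)\le\max\{n^2+4n,\ g_{\mathbb Z}(n-1)+\mu_n\},$$
which gives $g_{\mathbb Z}(n)=O(n^{36})$. ∎

## 8. What remains open

The worst case of $S(L)$ lies between $\Omega(n)$ and $O(n^8)$, and I do not expect the exponent 8 to be sharp. Theorem 1 is an existence result. Its proof uses shortest vectors and sublattices of least determinant, so it does not give a polynomial-time algorithm in growing dimension.
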